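\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\newcommand{\rr}{\mathsf r}
\newcommand{\DD}{\mathsf D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}

\begin{document}

\title[Smoothness of the semi-flat current]{Smoothness of the semi-flat current on minimal models of positive Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

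\begin{abstract}
The general fibres of the Iitaka fibration of a minimal model are singular Calabi-Yau varieties, and their Ricci-flat metrics fit together into the semi-flat current. Eyssidieux, Guedj and Zeriahi conjectured that this current is smooth on a Zariski open set.

We prove the conjecture for projective varieties, in every dimension and every K\"ahler class. More generally, in any projective family of klt Calabi-Yau or canonically polarized varieties, the K\"ahler-Einstein metrics vary smoothly over a Zariski open subset of the base. The singularities need not be isolated and may have moduli.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a projective variety with klt singularities and semi-ample canonical bundle, and let $j:X\to J$ be its Iitaka fibration. When $0<\dim J<\dim X$, the normalized K\"ahler-Ricci flow shrinks the fibres of $j$. Following Song and Tian \cite{ST12}, one studies it by comparison with the model $T_{can}+e^{-t}\omega_{SF}$. The current $T_{can}$ comes from a twisted K\"ahler-Einstein metric on $J$, and $\omega_{SF}$ is the {\em semi-flat current}.

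To define the latter, fix a K\"ahler form $\theta$ on $X$. A general fibre $X_y$, of dimension $m$, has torsion canonical bundle. By \cite{EGZ09} it carries a unique singular Ricci-flat metric
\begin{equation}\label{eq:norm}
\omega_y=\theta|_{X_y}+dd^c\rho_y,\qquad \rho_y\in L^\infty(X_y),\qquad \int_{X_y}\rho_y\,\theta^m=0 .
\end{equation}
One sets $\rho(x)=\rho_{j(x)}(x)$ and $\omega_{SF}=\theta+dd^c\rho$.

Eyssidieux, Guedj and Zeriahi proved that $T_{can}$ is smooth on a Zariski open set, and conjectured the same for $\omega_{SF}$ \cite[Conjecture C]{EGZ18}. They observed that this follows from the implicit function theorem if the general fibre is smooth, and from its orbifold version if $m\le 2$. Our first result removes these restrictions.

\medskip
\noindent {\bf Theorem A.}
{\it Let $X$ be a projective variety with klt singularities and semi-ample canonical bundle, and let $\theta$ be any K\"ahler form on $X$. The semi-flat current $\omega_{SF}$ is smooth on a non-empty Zariski open subset of $X$.}
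\medskip

In particular the hypothesis of the convergence theorem \cite[Theorem D]{EGZ18} always holds for projective $X$. The conjecture was formulated for K\"ahler varieties. Our proof uses that $X$ is algebraic, and we do not treat the non-projective case.

The authors of \cite{EGZ18} expected the same regularity for canonically polarized fibres. We prove the two statements together.

\medskip
\noindent {\bf Theorem B.}
{\it Let $p:X\to Y$ be a projective surjective morphism with connected fibres between normal complex algebraic varieties. Assume that the generic fibre is klt of dimension $m$ and that one of the following holds.
\begin{enumerate}[(i)]
\item Its canonical bundle is torsion, $\theta$ is a $(1,1)$-form with smooth local potentials which is K\"ahler on the fibres, and $\rho_y$ is given by \eqref{eq:norm}.
\item Its canonical bundle is ample, $\theta$ is the curvature of a smooth fibrewise positive metric on $K_{X/Y}$ over a Zariski open subset of $Y$, and $\omega_y=\theta|_{X_y}+dd^c\rho_y$ solves $\omega_y^m=e^{\rho_y}v_y$, where $v_y$ is the volume form attached to that metric.
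\end{enumerate}
Then there is a non-empty Zariski open set $Y^\circ\subset Y$ such that $\rho$ is $C^\infty$ on $\bigcup_{y\in Y^\circ}X_y^{reg}$, and the functions
$$
y\longmapsto \int_{X_y}\rho_y\;\omega_y^{l}\wedge\theta^{m-l},\qquad 0\le l\le m,
$$
are $C^\infty$ on $Y^\circ$.}
\medskip

In case (ii) the K\"ahler-Einstein metrics induce a metric on the Deligne pairing $\langle K_{X/Y}^{m+1}\rangle$. Its curvature is the Weil-Petersson current.

\medskip
\noindent {\bf Corollary C.}
{\it The Weil-Petersson current of a projective family of canonically polarized klt varieties is a smooth form on a non-empty Zariski open subset of the base.}
\medskip

The closest earlier result that we know is due to Cao, Guenancia and P\u{a}un \cite[Theorem C]{CGP23}. They consider log smooth families of Kodaira dimension zero, with a K\"ahler class on the smooth total space, and prove that the relative potential is generically Lipschitz. They also show that $\omega_{SF}$ need not be semi-positive. Uniform bounds for $\rho_y$ are proved in \cite{DGG23}, and the continuity of the Weil-Petersson potential is studied in \cite{SSW20}.

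The difficulty is that there is no fixed space on which to differentiate the equation. Nearby fibres need not be locally isomorphic, and no asymptotic model of $\omega_y$ near its singular set is known in general. Our main tool is a metric equisingularity statement, Theorem \ref{thm:equi}. Informally, it says that over $Y^\circ$ every metric ball of a fibre, however small, extends to a holomorphic family of balls in the nearby fibres. The rescaled balls vary slowly, and the extensions can be chosen compatibly with inclusions. We then estimate the differences of order $k$ of the potentials on all balls at once, by induction on $k$.

We rely on the RCD property of singular K\"ahler-Einstein metrics, due to Guo, Song and Sturm \cite{GSS26} after Sz\'ekelyhidi \cite{Sze24}, on the theory of Donaldson and Sun \cite{DS17}, and on the boundedness theorem of Xu and Zhuang \cite{XZ24}. The results of \cite{DS17} are stated for limits of smooth manifolds. In the proof of Theorem \ref{thm:DS} we check that the properties used there hold for our fibres. Iteration modulo pluriharmonic functions comes from Chiu and Sz\'ekelyhidi \cite{CS23}, and the decomposition into bubbles and necks is as in \cite{Sun23}. On the algebraic side we use iterated discriminants, as in Zariski equisingularity (see \cite{PP17}), and a stratification modelled on those of Mostowski \cite{Mos85} and Halupczok \cite{Hal14}.

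\smallskip

Section \ref{sec:charts} shows that polynomials of a fixed degree describe the fibres at all scales. Section \ref{sec:equi} establishes metric equisingularity. {\it Theorems A and B} and {\it Corollary C} are proved in section \ref{sec:smooth}.

\section{Polynomial charts on the fibres}\label{sec:charts}

In this section we show that every metric ball in a fibre is embedded, with uniform bounds, by polynomials of a fixed degree.

\subsection{Setting}

Let $p:X\to Y$ be as in Theorem B. Set $\beta=0$ in case (i) and $\beta=1$ in case (ii). Normal curves are smooth, so we assume $m\ge2$.

After shrinking $Y$, it is smooth and affine, and $X\subset Y\times\PP^M$ is flat with klt fibres and has a simultaneous log resolution. Moreover some multiple $\ell K_{X/Y}$ is Cartier, and trivial if $\beta=0$. Cover $X$ by finitely many affine open sets $U$, each closed in some $Y\times\C^{M'}$ and carrying a generator $\Omega$ of $\ell K_{X/Y}$. We take $\Omega$ global if $\beta=0$, and write $z$ for the coordinates of $\C^{M'}$. For a suitable smooth local potential $\phi^0$ of $\theta$, the function $\phi=\phi^0+\rho$ solves
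\begin{equation}\label{eq:MA}
(dd^c\phi)^m=e^{\beta\phi+g(y)}\,|\Omega|^{2/\ell}\quad\text{on }X_y^{reg}.
\end{equation}
The function $g$ is smooth, as one sees by integrating on the resolution.

By \cite[Corollaries 1.1 and 1.2]{GSS26}, the completion of $(X_y^{reg},\omega_y)$ is a non-collapsed $RCD(-\beta,2m)$ space homeomorphic to $X_y$, with metric regular set $X_y^{reg}$. The singular set has zero capacity \cite[\S 2]{Sze24}. We freely use the standard tools on such spaces: volume comparison and convergence \cite{DPG18}, Poincar\'e and mean value inequalities, and the gradient estimate for harmonic functions \cite{Jia14}. We write $\Delta=\operatorname{tr}_{\omega_y}dd^c$.

Let $\cK\subset Y$ be compact. Constants $c,C>0$ and exponents $N$ may depend on $\cK$ and change from line to line.

\begin{lem}\label{lem:unif}
For $y\in\cK$ we have $|\rho_y|\le C$ and $\omega_y\ge c\,\theta$. The fibre derivatives of $\rho$ are locally bounded on $\bigcup X_y^{reg}$. The spaces $(X_y,\omega_y)$ vary continuously in the Gromov-Hausdorff topology, compatibly with their embeddings in $\PP^M$.
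\end{lem}

\begin{proof}
For the bound on $\rho_y$ see \cite{DGG23}. Holomorphic functions are Lipschitz, so $\operatorname{tr}_{\omega_y}\theta$ is bounded on each fibre. The Chern-Lu inequality gives $\Delta(\log\operatorname{tr}_{\omega_y}\theta-C\rho_y)\ge \operatorname{tr}_{\omega_y}\theta-C$. Add a small multiple of a quasi-psh function with poles on the singular set and apply the maximum principle. This gives $\omega_y\ge c\,\theta$. Higher order bounds follow from \eqref{eq:MA}. By uniqueness, $\omega_{y_i}\to\omega_y$ smoothly on $X_y^{reg}$ when $y_i\to y$.

Let $Z$ be a limit of the $X_{y_i}$, based at a regular point. It contains $X_y^{reg}$ and has volume at most $\vol X_y$. Hence $X_y^{reg}$ has full measure in $Z$, and $Z$ is compact. The embeddings converge to a Lipschitz map $Z\to X_y$. The set $Z\setminus X_y^{reg}$ has zero capacity, so the Sobolev-to-Lipschitz property shows that $Z$ is the completion of $X_y^{reg}$.
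\end{proof}

Cover $p^{-1}(\cK)$ by finitely many open sets, each relatively compact in some $U$ and in the domain of some $\phi^0$. The centre of a ball always comes with a choice of one of these sets, which sub-balls inherit. We fix $r_0$ so small that balls of radius $10r_0$ stay well inside $U$ and the domain of $\phi^0$.

\subsection{Blow-up limits}

All limits of sequences are taken along a fixed non-principal ultrafilter. A {\em blow-up limit} is a pointed limit $(Z,o)$ of $(X_{y_i},r_i^{-2}\omega_{y_i},x_i)$, where $x_i$ converges in $X$ and $r_i\to0$. We call it a {\em cone} if it is a metric cone with vertex $o$. By a diagonal argument, the tangent cones $C_o$ at $o$ and $C_\infty$ at infinity of a blow-up limit are cones in this sense.

Let $\cO_D(Z)$ be the space of holomorphic functions of growth order at most $D$. For a cone $C$ put $n_D(C)=\dim\cO_D(C)$. The {\em order} of a germ $f$ at $o$ is $\lim_{s\to0}\log\sup_{B(o,s)}|f|/\log s$.

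\begin{theo}\label{thm:DS}
The following statements hold, with data independent of $\cK$.
\begin{enumerate}[(a)]
\item A blow-up limit is a normal affine klt variety, and the convergence is smooth on its regular part. A cone which splits off $\R^{2m-3}$ is $\C^m$.
\item The volume densities of all cones form a finite set. The degrees of homogeneous holomorphic functions on them form a closed discrete set $\Sigma\subset[0,\infty)$. For $D\notin\Sigma$, the number $n_D$ is locally constant on the space of cones.
\item Let $D\notin\Sigma$. A blow-up limit satisfies $\dim\cO_D(Z)=n_D(C_\infty)$. At the base point $o$ of a blow-up limit or of a fibre, non-zero germs have order in $\Sigma$, and the ideal of germs of order $>D$ has colength $n_D(C_o)$.
\item There is $D_0>2$, $D_0\notin\Sigma$, such that $\cO_{D_0}(Z)$ embeds $Z$ for every blow-up limit $Z$.
\end{enumerate}
\end{theo}

\begin{proof}
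For limits of smooth polarized K\"ahler-Einstein manifolds, (a), (c) and the last assertion of (b) are contained in \cite[\S\S 2--3]{DS17}. It is also shown there that $\cO_D(Z)$ embeds $Z$ once the ring of $C_\infty$ is generated in degrees at most $D$. These arguments take place on the limit spaces. The approximating manifolds enter through four properties, which we check for the fibres.

{\it Cheeger-Colding theory.} It holds for non-collapsed RCD spaces \cite{DPG18}. The limits have no boundary \cite{BNS22}.

{\it The $L^2$ method.} The regular part of a small Stein open subset of a fibre carries a complete K\"ahler metric. So H\"ormander's estimate applies there to the trivial bundle with weight $e^{-\phi/r_i^2}$, which replaces the polarization. Holomorphic sections extend by normality, and satisfy the usual sup and gradient bounds by the RCD property.

{\it Smooth convergence off codimension four.} This is the argument of \cite[\S\S 4 and 6]{Sze24}, made local in \cite{GSS26}. The density at singular points of the fibres is bounded away from $1$. (Uniformity in $y$ also follows from the last paragraph of this proof, applied to one fibre at a time.) Hence almost Euclidean balls are smooth, and \cite{And90} gives smooth convergence on the regular set of the limit. A limit cone which splits off $\R^{2m-3}$ splits off $\C^{m-1}$. The $L^2$ method then gives finite maps of degree one from the approximating balls onto domains of $\C^m$. These balls are therefore smooth, and the cone is $\C^m$ by \cite{CCT02}.

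{\it A pluricanonical form.} Suitable multiples of $\Omega$ converge to a section of $\ell K$ of constant norm on the regular part of the limit. Since the volume is locally finite, the limit is klt.

It remains to prove the finiteness statements. By \cite{LX18}, a cone is a K-semistable Fano cone, and at its vertex, as at any point of a fibre, the density is $m^{-m}$ times the normalized volume. The normalized volume takes finitely many values at the points of the fibres \cite{Xu20}. By Lemma \ref{lem:unif} and volume comparison, the least of these values is a lower bound for all cones. By \cite{XZ24}, K-semistable Fano cones of given dimension with normalized volume bounded below form a bounded family, together with their torus actions. After stratifying this family, the multigraded Hilbert function is locally constant. So is the Reeb field, being the unique minimizer of the normalized volume. This gives (b) and a bound on the degrees of generators, hence (d).
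\end{proof}

The {\em regularity scale} $\rr(x)$ is the largest $s\le1$ such that $B(x,s)$ is regular and has curvature at most $s^{-2}$. It is $1$-Lipschitz. By (a), a ball of small radius $s$ which is close to a cone splitting off $\R^{2m-3}$ has $\rr\ge cs$ at its centre. The quantitative stratification theorem \cite{ABS19} therefore gives
\begin{equation}\label{eq:thin}
\vol\big(B(x,r)\cap\{\rr<sr\}\big)\le C s^3r^{2m}.
\end{equation}

The next lemma is due to Hein and Sun \cite{HS17} for smooth links, and to Chiu \cite{Chi24} for singular ones. We recall the proof.

\begin{lem}\label{lem:harm}
On a cone, a real homogeneous harmonic function of degree $D<2$ is the real part of a holomorphic function.
\end{lem}

\begin{proof}
Let $D>0$. The field $\xi=Jr\partial_r$ generates isometries, so it is enough to consider a complex harmonic function $u$ of degree $D$ with $\xi u=i\mu u$. The form $du\circ J-(i\mu/D)\,du$ is harmonic, coclosed and vanishes on $\partial_r$. It thus equals $r^D\alpha$, where $\alpha$ is a bounded coclosed $1$-form on the regular part of the link, with Hodge eigenvalue $D(D+2m-4)$.

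The link has $\operatorname{Ric}=2m-2$. So the symmetrized derivative $S$ of $\alpha$ satisfies $-\operatorname{div}S=\big(D(D+2m-4)-2(2m-2)\big)\alpha$, and the coefficient is negative. Pair with $\chi^2\bar\alpha$, for cut-off functions $\chi\to1$ with $\int|\nabla\chi|^2\to0$. We get $\alpha=0$. Hence $u$ is holomorphic or antiholomorphic.
\end{proof}

\subsection{Necks}

Fix a convergent sequence of centres $x_i$. A sequence of radii is a {\em bubble scale} if it equals $r_0$, or if it tends to $0$ and the limit is not a cone. In the second case the density of $C_\infty$ is smaller than that of $C_o$. By monotonicity of volume and (b), the number of bubble scales, up to bounded ratios, is at most the number $k_0$ of densities. A {\em neck} is the range of radii between two consecutive bubble scales, or below the last one. All limits inside a neck are cones. By (b) and connectedness they have the same $n_D$.

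Let $\|f\|_{x,r}$ be the quadratic mean of $f$ on $B(x,r)$, and set
$$
\gr(f,r)=\log_2\big(\|f\|_{x,r}/\|f\|_{x,r/2}\big).
$$
For $f$ holomorphic on a cone, $\|f\|_{o,r}^2=\sum_{D\in\Sigma}c_Dr^{2D}$ with $c_D\ge0$. So $\gr(f,r)$ is constant or strictly increasing in $r$, and tends to a point of $\Sigma$ as $r\to0$. A compactness argument gives the three annulus lemma of \cite{DS17} in the following form. Let $[D',D]$ be disjoint from $\Sigma$. There is a power $A$ of $2$ such that, for holomorphic $f$ and radii in a neck at ratio at least $A$ from its ends,
\begin{equation}\label{eq:three}
\gr(f,r)\le D\ \Longrightarrow\ \gr(f,r/2)\le D\ \text{ and }\ \gr(f,r/A)\le D'.
\end{equation}

\begin{lem}\label{lem:poly}
There is an integer $q$, independent of $\cK$, such that for every blow-up limit $Z$, each element of $\cO_{D_0}(Z)$ is a locally uniform limit of polynomials in $z$ of degree at most $q$.
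\end{lem}

\begin{proof}
Let $(Z',o')$ be the limit at a bubble scale. Suppose that limits of polynomials of degree at most $q'$ embed $Z'$ near $o'$. At the scale $r_0$ this holds with $q'=1$. Holomorphic functions are Lipschitz, so the $k$-th power of the maximal ideal consists of germs of order at least $k$. By (c), the polynomials of degree at most $D_0$ in the embedding coordinates contain a space $P$ of dimension $n_{D_0}(C_{o'})$ whose non-zero elements have order $<D_0$. It is a limit of spaces $P_i$ of polynomials of degree at most $D_0q'$.

Let $Z$ be the limit at a scale in the next neck, or at its lower end. A non-zero $f\in P$ has $\gr(f,s)<D_0$ for arbitrarily small dyadic $s$. By \eqref{eq:three}, the elements of $P_i$ have $\gr\le D_0$ down the neck. After renormalization, $P_i$ therefore converges to a subspace of $\cO_{D_0}(Z)$ of the same dimension. By (c) this is all of $\cO_{D_0}(Z)$, which embeds $Z$ by (d). The induction has at most $k_0$ steps.
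\end{proof}

\subsection{Charts}

Shrink $Y$ so that, for each $U$, fixed monomials $1,e_1,\dots,e_\nu$ form a basis of the polynomials of degree at most $q$ on every $U\cap X_y$. Put $\mathbf e=(e_1,\dots,e_\nu)$. Let $\cH_y$ be the space of real parts of these polynomials, and $V_x$ the space of those vanishing at $x$. Let $F_{x,r}$ be a basis of $V_x$ which is orthonormal for $\|\cdot\|_{x,r}$. We view it as a closed embedding of $U\cap X_y$ in $\C^\nu$.

\begin{prop}\label{prop:chart}
The following hold for $y\in\cK$, $x\in X_y$ and $r\le r_0$.
\begin{enumerate}[(1)]
\item $\|f\|_{x,r}\le C\|f\|_{x,r/2}$ for polynomials of degree at most $q$ and for their real parts.
\item If $x'\in U\cap X_y$ and $s=d(x,x')/r$, then $|F_{x,r}(x')|\ge c\min(s,s^N)$. If $sr\le r_0$, then also $|F_{x,r}(x')|\le C\max(s,s^N)$.
\item If $\rr(x)\ge r$, then $|dF_{x,r}(v)|\ge c|v|/r$ for $v\in T_xX_y$.
\item Let $\e>0$ and $s\le1/2$. For any function $v$ on $B(x,r)$ with bounded Laplacian there is $h\in\cH_y$ such that
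$$
\sup_{B(x,sr)}|v-h|\le C_\e\, s^{2-\e}\Big(r^{-2m}\int_{B(x,r)}|v|+r^2\sup_{B(x,r)}|\Delta v|\Big).
$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) It suffices to bound $\gr(f_i,r_i)$ along any sequence. At the scale $r_0$ the normalized $f_i$ have a non-zero limit. It has finite order, so \eqref{eq:three} bounds $\gr$ through the first neck. The renormalized $f_i$ then have a non-zero limit at the next bubble scale, and we repeat the argument. The case of real parts follows from the gradient estimate.

(2) and (3). Arguing by contradiction with Lemma \ref{lem:poly} and (d), or with Lemma \ref{lem:unif} when $r\not\to0$, we obtain (3) and the case $s=1$ of (2). For $f\in V_x$ and $s\le1$, statement (1) and the gradient estimate give $cs^N\|f\|_{x,r}\le\|f\|_{x,sr}\le Cs\|f\|_{x,r}$. This proves (2) when $sr\le r_0$. When $sr>r_0$, some coordinate function separates $x$ from $x'$ by a definite amount.

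(4) Let $\alpha(r)$ be the $\|\cdot\|_{x,r}$-distance from $v$ to $\cH_y$. At radii where the ball is close enough to a cone,
$$
\alpha(r/2)\le 2^{-2+\e}\alpha(r)+C_\e r^2\sup|\Delta v| .
$$
Indeed, normalized counterexamples converge to a harmonic function of norm at most $1$ on the unit ball of a cone. Its part of degree $<2$ is a limit of elements of $\cH_{y_i}$, by Lemmas \ref{lem:harm} and \ref{lem:poly}. The remaining part has norm at most $1/4$ on the half ball, a contradiction. The number of other dyadic radii is bounded in terms of $\e$, and for them $\alpha(r/2)\le C\alpha(r)$. Iterate and use the mean value inequality.
\end{proof}

We fix $c_1>0$ such that $|F_{x,r}(x')|\le 2c_1$ implies $d(x,x')\le r$.

\section{Equisingularity of the K\"ahler-Einstein metrics}\label{sec:equi}

We now move the embeddings $F_{x,r}$ to nearby fibres by an algebraic construction, and prove that they still describe metric balls there.

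\subsection{Orders of magnitude}

Fix sequences $\delta_i\to0$, $y_i$ and $v_i$, where $y_i$ converges to an interior point of $\cK$ and $v_i$ is a unit vector in local coordinates on $Y$. From now on every object is a sequence indexed by $i$. We omit the index, and statements are meant for almost all $i$ along the ultrafilter. We write $X_t,\omega_t,d_t,\cH_t$ for the objects over $y+tv$. We write
$$
A\preceq A'\ \text{ if } A\le\delta^{-\e}A'\text{ for every }\e>0,\qquad
A\ll A'\ \text{ if } A\le\delta^{\e}A'\text{ for some }\e>0,
$$
and $A\approx A'$ if $A\preceq A'\preceq A$. For positive quantities, exactly one of $A\ll A'$ and $A'\preceq A$ holds. We call $r$ {\em moderate} if it is at least some fixed power of $\delta$. A bound which holds for all sequences of points is uniform, as one sees by choosing a nearly worst point for each $i$.

Let $\D$ be the set of complex $t$ with $|t|\ll1$. A holomorphic map on $\D$ is a sequence of holomorphic maps on discs of radius $\approx1$. A {\em section} is a holomorphic map $t\mapsto a(t)\in X_t$. A holomorphic vector valued function $u$ is {\em steady} if $|u(t)|\preceq|u(0)|$ for all $t\in\D$. By Cauchy's estimate this implies
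\begin{equation}\label{eq:steady}
|u(t)-u(0)|\preceq|t|\,|u(0)| .
\end{equation}
So a steady function vanishes everywhere or nowhere, and any point of $\D$ can serve as the origin.

A basis $F$ of $V_x$ is a {\em chart for $(x,r)$} if it differs from $F_{x,r}$ by a matrix $G$ with $|G|+|G^{-1}|\preceq1$. The next lemma says that the charts at a point, for all radii together, are described by a bounded number of parameters.

\begin{lem}\label{lem:pieces}
There is $L$, independent of $\cK$, with the following property. Let $x\in X_0$ and let $r$ be moderate. There are $L$ bases of $V_x$ such that, for each $R$ with $r\preceq R\le r_0$, one of them becomes a chart for $(x,R)$ after its elements are multiplied by constants.
\end{lem}

\begin{proof}
We first show that on a cone, a limit $f$ of polynomials of degree at most $q$ has degree at most some $D_1$ independent of $\cK$. It has polynomial growth by Proposition \ref{prop:chart}(1). By a dimension count, any $m+1$ polynomials of degree at most $q$ on a fibre satisfy a non-trivial relation of degree at most some fixed $k$. Apply this to approximations of $f$ and of algebraically independent $h_1,\dots,h_m\in\cO_{D_0}$. In the limit we get a non-trivial relation $\sum P_l(h)f^l=0$. Comparing top degrees gives $\deg f\le kD_0=:D_1$.

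On a neck, \eqref{eq:three} shows that the numbers $\gr(f,2^{-l})$ are within $\e$ of a non-increasing sequence in $\Sigma$, apart from a number of them bounded in terms of $\e$. Hence $\log\|f\|_{x,R}$ is a convex function of $\log R$ up to an error $o(|\log\delta|)$.

Let $H(R)$ be the Gram determinant of a basis of $V_x$ for $\|\cdot\|_{x,R}$. On a cone the Cauchy-Binet formula gives $H(R)=\sum c_DR^{2D}$ with $c_D\ge0$. Here $D$ runs over the finite set $\Sigma'$ of sums of $\nu$ elements of $\Sigma\cap[0,D_1]$. So \eqref{eq:three} also holds for $H^{1/2}$ and $\Sigma'$. Each neck thus splits into at most $|\Sigma'|$ intervals on which $\log H$ is affine in $\log R$ up to $o(|\log\delta|)$.

On such an interval choose a basis $(f_l)$ which is orthogonal at both ends. Then $H=\prod\|f_l\|_{x,R}^2$ at the ends, and convexity gives $\prod\|f_l\|_{x,R}^2\preceq H(R)$ in between. The unit vectors $f_l/\|f_l\|_{x,R}$ have Gram determinant $\approx1$, so they form a chart. Take $L=k_0|\Sigma'|$.
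\end{proof}

\subsection{Algebraic motions}

\begin{lem}\label{lem:lift}
For every finite set $\cP'\subset\C[u,w]$, where $u$ and $w$ are tuples of variables, there is a finite set $\cP\subset\C[u]$ with the following property. If the elements of $\cP$ are steady along a holomorphic map $u(t)$, then any value $w(0)$ extends to a holomorphic map $w(t)$ such that the elements of $\cP'$ are steady along $(u(t),w(t))$.
\end{lem}

\begin{proof}
By induction we may assume that $w$ is a single variable. Put in $\cP$ all coefficients of the elements of $\cP'$. Their degrees in $w$ are then constant along $u(t)$. For each possible list of degrees, let $\zeta_1,\dots,\zeta_k$ be the roots of the product of the non-zero polynomials. Put in $\cP$ the coefficients of $\prod_{l\ne l'}(T-\zeta_l+\zeta_{l'})$, multiplied by a power of the leading coefficient to clear denominators.

On a disc of radius $\approx1$, all these coefficients stay within a factor $2$ of their initial size. The number of coinciding pairs of roots is then constant, so the roots are holomorphic in $t$. By the Newton polygon, each non-zero $|\zeta_l-\zeta_{l'}|$ lies within a bounded factor of one of at most $k^2$ fixed numbers. By continuity it stays within a bounded factor of its initial value.

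Let $\zeta(0)$ be a root nearest to $w(0)$, and put $w(t)=w(0)+\zeta(t)-\zeta(0)$. If there is no root, keep $w$ constant. For each $l$,
$$
|w(t)-\zeta_l(t)|\le|w(0)-\zeta(0)|+C|\zeta(0)-\zeta_l(0)|\le (1+2C)\,|w(0)-\zeta_l(0)| .
$$
So every linear factor is steady, as are the leading coefficients.
\end{proof}

We say that $\cP$ is obtained by {\em eliminating} $w$. We now define closed algebraic sets
$$
X=S_n\supset S_{n-1}\supset\dots\supset S_{-1}=\emptyset,\qquad n=\dim X,\quad\dim S_k\le k .
$$
Suppose that the $S_l$, $l\ge k$, are known, and fix $U$. Take as variables $y$, points $a^*,b,b_k,\dots,b_n,x$ of $\C^{M'}$, and $\nu\times\nu$ matrices $G_1,\dots,G_L$. Put $G_0=I$ and $f_\iota(x)=G_\iota(\mathbf e(x)-\mathbf e(b))$. Start with the following polynomials:
\begin{itemize}
\item the equations at $(y,x)$ of $U$, of the singular locus of the fibres, and of the $S_l$, $l\ge k$;
\item the components of $x$ and of the $f_\iota(x)$;
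\item the functions $(dh_1\wedge\dots\wedge dh_m)^{\otimes\ell}/\Omega$, where $h_1,\dots,h_m$ are components of $x$ or of one $f_\iota(x)$. These are regular on $U$ by normality.
\end{itemize}
Eliminate $x$. Then add:
\begin{itemize}
\item the equations of $U$ at $(y,b)$ and of $S_l$ at $(y,b_l)$;
\item the components of $b$, $f_\iota(a^*)$ and $f_\iota(b_l)$;
\item the determinants $\det G_\iota$ and the entries of $G_\iota\operatorname{adj}(G_{\iota'})$.
\end{itemize}
Eliminating $b$, the $b_l$ and the $G_\iota$ gives a finite set $\cP_k$ of polynomials in $(y,a^*)$. Define $S_{k-1}$ as the union of the closures of the sets $S'\cap U\cap\{P=0\}$. Here $S'$ runs over the irreducible components of $S_k$, $U$ over the affine cover, and $P$ over the elements of $\cP_k$ which are not identically zero on $S'\cap U$.

Finally, run the construction once more with all the $S_l$ and without $a^*$. This gives polynomials in $y$. Let $Y^\circ$ be a non-empty Zariski open set on which each of them vanishes everywhere or nowhere, and over which every $S_k$ is flat. Since $q$ and $L$ do not depend on $\cK$, neither does $Y^\circ$. {\em From now on $\cK\subset Y^\circ$.}

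\begin{defi}
A {\em frame} along a section $a$, down to a moderate radius $r$, consists of bases $F_{R,t}$ of $V_{a(t)}$, for $r\preceq R\le r_0$, which are holomorphic in $t$ and satisfy the following conditions.
\begin{enumerate}[(F1)]
\item $F_{R,0}=F_{a(0),R}$. The coordinates of $a(t)$ are steady. So are all transition matrices between the bases $F_{R,t}$, $F_{R',t}$ and $\mathbf e-\mathbf e(a(t))$.
\item Every point of $U\cap X_{t_0}$, $t_0\in\D$, lies on a {\em test section} $x(t)$ in $U$ which is everywhere regular or everywhere singular, and along which $F_{R,t}$ is steady. In the regular case the vector $\Lambda^m dF_{R,t}/\Omega^{1/\ell}$ is steady too.
\end{enumerate}
\end{defi}

By Lemma \ref{lem:lift} and the choice of $Y^\circ$, condition (F2) also holds for the coordinates $z$ in place of $F_{R,t}$.

\begin{lem}\label{lem:frame}
Let $a^*$ be a section in $U$ along which $\cP_k$ is steady, and let $r$ be moderate. Let $b\in U\cap X_0$, and let $b_l\in S_l\cap U\cap X_0$ be given for some indices $l\ge k$. These points extend to sections $b(t)$ and $b_l(t)\in S_l$, and there is a frame along $b$ down to $r$ such that:
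\begin{itemize}
\item $F_{R,t}(a^*(t))$ and $F_{R,t}(b_l(t))$ are steady;
\item test sections through points of $S_l$, $l\ge k$, stay in $S_l$.
\end{itemize}
The same holds with $k=0$ and no section $a^*$.
\end{lem}

\begin{proof}
Let the initial matrices $G_\iota$ represent the bases of Lemma \ref{lem:pieces}, and apply Lemma \ref{lem:lift} twice. For each $R$ we have $F_{b(0),R}=GG'f_\iota$ for some $\iota$, with $G'$ diagonal and $|G|+|G^{-1}|\preceq1$. Define $F_{R,t}$ by the same formula, with $G$ and $G'$ independent of $t$. Steadiness of each component is preserved by $G'$, and steadiness in norm is preserved by $G$.
\end{proof}

\subsection{Transport to nearby fibres}

A {\em framed ball} $Q=(a,R)$ is a section with a frame down to a moderate radius $R\ll1$. When working on $Q$ we write $F_t=F_{R,t}$, and we rescale metrics, volume forms and $\rr$ so that the radius becomes $1$. The {\em $\mu$-thick part} of $Q$ is
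$$
T_\mu=T_\mu(Q)=B(a(0),10)\cap\{\rr\ge\mu\}\subset X_0 .
$$
We also allow $Q$ to be {\em the fibre}. Then $R=1$, $T_\mu=\{\rr\ge\mu\}$, and $F_t$ is the inclusion in $\PP^M$. A quantity is {\em polynomially bounded} if it is $\preceq\mu^{-N}$, where $N$ depends only on $\cK$ and on the number of derivatives involved.

\begin{lem}\label{lem:Phi}
Let $\mu\ll1$ and $|t|\le\mu^N$, with $N$ large.
\begin{enumerate}[(1)]
\item For $x\in T_\mu$, the normal space to $F_0(X_0)$ at $F_0(x)$ meets $F_t(X_t)$ in a unique nearby point $F_t(\Phi_t(x))$. This defines an open embedding $\Phi_t:T_\mu\to X_t^{reg}$. The pull-backs by $\Phi_t$ of $F_t$, of the complex structure and of $|\Omega|^{2/\ell}$ have polynomially bounded derivatives in $(t,x)$.
\item Suppose that $F_t$ is a chart for $(a(t),R)$, or that $Q$ is the fibre. Then $\Phi_t^*\omega_t$, its inverse and its derivatives in $x$ are polynomially bounded, and $\rr\ge\mu^N$ on $\Phi_t(T_\mu)$. Conversely, $\Phi_t(T_\mu)$ contains all points with $\rr\ge\mu^{1/N}$ and, for a ball, $|F_t|\le c_1$.
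\end{enumerate}
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:chart} to the ball of radius $\mu$ around $x$. Its orthonormal chart differs from $F_0$ by an affine map which is polynomially bounded together with its inverse. So in a Euclidean ball of radius $\mu^{N_1}$ around $F_0(x)$, the whole of $F_0(X_0)$ is a graph of small slope over its tangent space.

By (F2) and \eqref{eq:steady}, a point of $F_t(X_t)$ in the half ball is at distance $\preceq|t|$ from a point of this graph. It is regular, and the tangent space and the form $\Omega$ are nearly the same at the two points. Hence the union of the $F_t(X_t)$ projects by a proper local biholomorphism onto the product of a disc in $t$ and a ball in the tangent space. This covering has one sheet at $t=0$. So the $F_t(X_t)$ are graphs which depend holomorphically on $t$, and (1) follows from Cauchy's estimates. For the fibre one argues in the coordinates $z$.

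If $F_t$ is a chart, the gradient estimate gives $F_t^*\omega_{euc}\preceq\omega_t$. With \eqref{eq:MA} and (1), this shows that $\omega_t$ is equivalent to the Euclidean metric on the graph, with polynomially bounded ratio. Calabi's interior estimates depend polynomially on this ratio \cite{SW12}, which proves the first part of (2). The converse follows by exchanging the roles of $0$ and $t$.
\end{proof}

By \eqref{eq:thin} we can choose a ball $W_Q$ of radius $c$, inside the unit ball of $Q$, on which $\rr\ge c$.

If $Q$ is the fibre and $\beta=0$, let $\hat\rho$ differ from $\rho$ by a constant on each $X_t$, chosen so that $\int_{W_Q}\hat\rho\circ\Phi_t=0$. If $\beta=1$, let $\hat\rho=\rho$. For the fibre we set $\f_t=\p_t=\hat\rho\circ\Phi_t$. From now on $\phi=\phi^0+\hat\rho$.

If $Q$ is a framed ball, let $\Pi_tu$ be the element of $\Phi_t^*\cH_t$ such that $u-\Pi_tu$ is orthogonal to $\cH_0$ in $L^2(W_Q)$. By Proposition \ref{prop:chart}(1) and Lemma \ref{lem:Phi}, this is a bounded operator with polynomially bounded derivatives in $t$. We set
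$$
\f_t=\phi\circ\Phi_t,\qquad \p_t=R^{-2}(1-\Pi_t)\f_t .
$$
Thus $\p_t$ is a potential of the rescaled metric. If $F_t$ is a chart, Proposition \ref{prop:chart}(4) applied to $\phi$ on $X_t$ shows that $|\p_t|\preceq1$. The derivatives of $\f_t$ and $\p_t$ in $x$ are then polynomially bounded.

Let $Q'$ be a framed ball of radius $sR$, $s\ll1$, with initial centre in $B(a(0),5)$. Suppose that the affine map taking $F_t$ to $F'_t$ and its inverse are $\preceq s^{-N}$ on $\D$. For two radii of the same frame this follows from (F1). Then $\Gamma_t=\Phi_t^{-1}\circ\Phi'_t$ is the identity at $t=0$, and its derivatives on $T_\mu(Q')$ are $\preceq(s\mu)^{-N}$. We have
\begin{equation}\label{eq:change}
\f'_t=\f_t\circ\Gamma_t,\qquad s^2\p'_t=(1-\Pi'_t)(\p_t\circ\Gamma_t).
\end{equation}
If $Q$ is the fibre, the same holds for every framed ball $Q'$, after adding $\phi^0\circ\Phi_t$ to $\f_t$ and $\p_t$. That term is smooth in $(t,x)$ with polynomial bounds, and will always be absorbed in the errors.

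\subsection{Two linear estimates}

In this subsection, either $B$ is a ball of radius $\approx1$ in a fibre rescaled at a scale $R\ll1$ and $\mathcal L=\Delta$, or $B$ is a whole fibre and $\mathcal L=\Delta-\beta$. Let $\chi$ be a cut-off function supported in $\{\rr>\mu\}$ and equal to $1$ on $\{\rr\ge2\mu\}$, with $\mu|\nabla\chi|+\mu^2|\Delta\chi|\le C$.

\begin{lem}\label{lem:remove}
Let $\mu\ll1$, and let $w$ be smooth with $|w|\preceq A$ on $B\cap\{\rr\ge\mu\}$. There is a function $v$ on $B$ such that $\mathcal Lv-\chi\mathcal Lw$ is a constant of size $\preceq A\mu$, and
$$
\|v-\chi w\|_{L^1(B)}\preceq A\mu^{1/2},\qquad |v-w|\preceq A\mu^{1/4}\ \text{ on }\tfrac12B\cap\{\rr\ge\mu^{1/8m}\}.
$$
Here $\frac12B=B$ for a whole fibre.
\end{lem}

\begin{proof}
Up to the normalization of $\Delta$, we have $\mathcal L(\chi w)-\chi\mathcal Lw=2\operatorname{div}(w\nabla\chi)-w\Delta\chi$. By \eqref{eq:thin}, $\|w\nabla\chi\|_{L^2}\preceq A\mu^{1/2}$ and $\|w\Delta\chi\|_{L^1}\preceq A\mu$. Let $\chi w-v$ solve the equation with this right hand side and zero boundary values. For a whole fibre with $\beta=0$, subtract the mean of the right hand side and take the solution with mean zero.

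The $L^1$ bound follows from the energy estimate for the first term and from the $L^1$ boundedness of the Green operator for the second. On $\{\rr>2\mu\}$ the function $\mathcal L(\chi w-v)$ is constant. The mean value inequality on balls of radius $\frac12\mu^{1/8m}$ gives the pointwise bound.
\end{proof}

\begin{lem}\label{lem:decay}
Let $\lambda\ll1$ be moderate and $\mu=\lambda^{32m}$. Let $w$ be smooth with $|w|\preceq A$ on $B\cap\{\rr\ge\mu\}\subset X_0$.
\begin{enumerate}[(1)]
\item Let $B$ be a ball centred at $x$. Suppose that $|\Delta w|\preceq E+\lambda A$, and that $|w|\preceq E$ where $\rr\ge\lambda$. Then there is $h\in\cH_0$ with
$$
|w-h|\preceq\lambda^2(E+\lambda A)\quad\text{on }B(x,10\lambda)\cap\{\rr\ge\lambda^2\}.
$$
\item Let $B=Q$ be the fibre. Suppose that $|\mathcal Lw|\preceq\lambda^5A$, and that $\int_{W_Q}w=0$ if $\beta=0$. Then $|w|\preceq\lambda^5A$ on $\{\rr\ge\lambda^4\}$.
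\end{enumerate}
\end{lem}

\begin{proof}
Take $v$ from Lemma \ref{lem:remove}. Then $|v-w|\preceq\lambda^5A$ on $\frac12B\cap\{\rr\ge\lambda^4\}$. In case (1), \eqref{eq:thin} gives $\int_B|v|\preceq E+\lambda^3A$, and we apply Proposition \ref{prop:chart}(4) to $v$. In case (2), $|\mathcal Lv|\preceq\lambda^5A$. This bounds $v$ if $\beta=1$, and its oscillation if $\beta=0$.
\end{proof}

\subsection{Frames consist of charts}

Frames were constructed using only the metric of $X_0$. We now show that they describe the metrics of the nearby fibres.

\begin{prop}\label{prop:stable}
There are $\gamma,\gamma'\in(0,1)$, depending only on $\cK$, with the following property. Let $t\in\D$ and $\tau=\max(|t|,\delta)$. For every framed ball $Q=(a,R)$, the basis $F_t$ is a chart for $(a(t),R)$. For every framed ball, and for the fibre,
$$
|\p_t-\p_0|+|\f_t-\f_0|\preceq\tau^\gamma\quad\text{on }T_{\tau^{\gamma'}}(Q).
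$$
\end{prop}

\begin{proof}
Choose $\tau\ll\mu_0\ll\mu_1\ll\sigma\ll\lambda\ll1$, each being the previous one raised to a sufficiently small power depending only on $\cK$. Put
$$
u=\p_t-\p_0,\qquad \hat u=\f_t-\f_0,\qquad E(Q)=\sup_{T_\lambda}\,(|u|+|\hat u|).
$$
We prove by descending induction on the radius that $F_t$ is a chart and $E(Q)\preceq\sigma$.

If $F_t$ is a chart or $Q$ is the fibre, then $|u|\preceq1$ on $T_{\mu_0}$. On this set the pulled back complex structures and forms $|\Omega|^{2/\ell}$ at $0$ and $t$ differ by $\preceq\tau\mu_0^{-N}$. Let $\Delta_t$ be the Laplacian of $\Phi_t^*\omega_t$. Lemma \ref{lem:Phi}, equation \eqref{eq:MA} and the concavity of $\log\det$ give
\begin{equation}\label{eq:two}
\Delta_0u\ge\beta\hat u-\sigma^2,\qquad \Delta_tu\le\beta\hat u+\sigma^2\qquad\text{on }T_{\mu_0}.
\end{equation}
We shall apply Lemma \ref{lem:remove} with $\mu=\mu_1$, to $u$ on $X_0$ and to $-u\circ\Phi_t^{-1}$ on $X_t$. By Lemma \ref{lem:Phi}(2) the second function is defined where needed, and in both cases the pointwise bound is available on $T_{\sigma^m}$.

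\smallskip
\noindent{\bf Step 1.} Let $Q$ be the fibre, so that $\hat u=u$. If $\beta=1$, the maximum principle for $\Delta-1$ on the two fibres gives $|u|\preceq\sigma^2$ on $T_\sigma$. If $\beta=0$, Green's formula bounds $u$ on $T_\sigma$ from above by the mean of $\chi u$ on $X_0$, and from below by the corresponding mean on $X_t$, up to errors $\preceq\sigma^2$. By \eqref{eq:thin} these means differ by $\preceq\sigma^2$. Since $\int_{W_Q}u=0$, we again get $|u|\preceq\sigma^2$ on $T_\sigma$. By \eqref{eq:change}, $E(Q')\preceq\sigma$ for all framed balls of radius $\succeq\lambda^2$.

\smallskip
\noindent{\bf Step 2.} Let $R\preceq\lambda$, and suppose that $F_t$ is a chart and $E(Q)\preceq\sigma$. We show that $u$ does not concentrate near the singular set. The identity $\f_t=R^2\p_t+\Pi_t\f_t$ gives
\begin{equation}\label{eq:hat}
|\hat u|\preceq\sigma+\lambda^2|u|\quad\text{on }T_{\mu_0}.
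\end{equation}
Let $M(s)$ be the supremum of $|u|$ on $T_{\sigma^m}\cap\{|F_0|\le s\}$, and fix constants $s<s'\le c_1$. The maps $F_0$ and $F_t$ have Lipschitz constants $\preceq1$. Around a point of this set, and around its image in $X_t$, there are therefore balls of radius $\approx1$ on which $|F_0|$, respectively $|F_t|$, is at most $(s+s')/2$.

On these two balls use \eqref{eq:two}, Lemma \ref{lem:remove} and the mean value inequality with right hand side in $L^{2m}$. The two volume forms are comparable under $\Phi_t$. With norms taken over $T_{\mu_0}\cap\{|F_0|\le s'\}$, we obtain
$$
M(s)\preceq\sigma+\|u\|_{L^1}+\lambda^2\|u\|_{L^{2m}}\preceq\sigma+\lambda^2M(s').
$$
The second inequality follows from \eqref{eq:thin}, by splitting the domain at $\rr=\lambda$ and $\rr=\sigma^m$. Since $M(c_1)\preceq1$, finitely many iterations give $M(c_1/2)\preceq\sigma$.

\smallskip
\noindent{\bf Step 3.} Put $\mu=\lambda^{32m}$. On $T_\mu\cap\{|F_0|\le c_1/4\}$, interpolation with the bounds on higher derivatives gives $|\nabla^2u|\preceq\sigma^{3/4}\lambda^{-N}$. Linearizing \eqref{eq:MA}, we find $|\Delta_0u-\beta\hat u|\preceq\sigma^{3/2}\lambda^{-N}$. Hence $|\Delta_0u|\preceq\sigma$ by \eqref{eq:hat}. Apply Lemma \ref{lem:decay}(1) with $A=E=\sigma$. Together with \eqref{eq:change} and \eqref{eq:hat}, it shows that $Q'=(a,\lambda R)$ satisfies $E(Q')\preceq\sigma$.

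\smallskip
\noindent{\bf Step 4.} It remains to see that $F'_t$ is a chart, for the balls $Q'$ reached in Steps 1 and 3. By interpolation, $\Phi_t$ is an isometry up to a factor $1+o(1)$ on $W_{Q'}$. By (F1), $F'_t\circ\Phi_t-F'_0=o(1)$ there. Let $x'$ be the image of the centre of $W_{Q'}$, and $R'$ the radius of $Q'$. Proposition \ref{prop:chart}(1), applied on both fibres, shows that $F'_t-F'_t(x')$ is a chart for $(x',R')$. It is bounded at $a(t)$, where $F'_t$ vanishes. So $d_t(a(t),x')\preceq R'$ by Proposition \ref{prop:chart}(2), and $F'_t$ is a chart for $(a(t),R')$.

Any moderate radius is reached in finitely many steps. We define $\gamma$ and $\gamma'$ by $\sigma=\tau^\gamma$ and $\lambda=\tau^{\gamma'}$.
\end{proof}

\subsection{Compatible motions of balls}

We need a class of framed balls in which one can pass to sub-balls any number of times, without shrinking $Y^\circ$ further. This is the purpose of the sets $S_k$. In this subsection distances are not rescaled.

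\begin{defi}
A framed ball $(a,r)$ is {\em admissible} if for each $R$ with $r\preceq R\ll1$ there are an index $k$ and a section $a^*$ of $S_k$ such that
$$
d_t(a(t),a^*(t))\preceq R\ll d_t(a(t),S_{k-1}\cap X_t)\qquad\text{for all }t\in\D .
$$
We call $a^*$ an {\em anchor} at the radius $R$.
\end{defi}

If $(a,r)$ is admissible, so is $(a,R)$ for $r\preceq R\ll1$.

\begin{theo}\label{thm:equi}
Let $b\in X_0$ and let $r'\ll1$ be moderate. Then $b$ extends to an admissible ball $(b,r')$. Moreover, let $(a,r)$ be admissible, with $r'\preceq r$ and $d_0(a(0),b)\preceq r$. Then the extension can be chosen so that $d_t(a(t),b(t))\preceq r$ for all $t\in\D$.
\end{theo}

\begin{proof}
We prove the second assertion. The first is proved in the same way, using Lemma \ref{lem:frame} without $a^*$.

Let $a^*\subset S_k$ be an anchor of $a$ at the radius $r$. It lies in an irreducible component $S'$ of $S_k$. We claim that each $P\in\cP_k$ is steady along $a^*$. We may assume that $P$ is not identically zero on $S'$. As $a^*$ avoids $S_{k-1}$, the function $P(a^*(t))$ is bounded and has no zero. The chordal distance from a point of $X_y$ to $S_{k-1}\cap X_y$ is semialgebraic, and it is continuous by flatness. At $a^*(0)$ it is moderate, by Proposition \ref{prop:chart}(2). The \L ojasiewicz inequality shows that $|P(a^*(0))|$ is moderate. Harnack's inequality for $C-\log|P(a^*(t))|$ then gives
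$$
\big|\log|P(a^*(t))|-\log|P(a^*(0))|\big|\preceq|t|\,|\log\delta|,
$$
which proves the claim.

For each $l\ge k$ choose a point $b_l\in S_l\cap X_0$ nearest to $b$, and apply Lemma \ref{lem:frame}. Let $r'\preceq R\ll1$. By Propositions \ref{prop:stable} and \ref{prop:chart}(2),
$$
d_t(b(t),x)\preceq R\iff|F_{R,t}(x)|\preceq1 .
$$
So each of the conditions
$$
d_t(b(t),a^*(t))\preceq R,\qquad d_t(b(t),b_l(t))\preceq R,\qquad d_t(b(t),S_l\cap X_t)\preceq R\quad(l\ge k)
$$
holds for all $t$ or for none. For the last one we use test sections. In particular $d_t(a(t),b(t))\preceq r$.

For $R\succeq r$, the anchors of $a$ are anchors of $b$. For $r'\preceq R\preceq r$, let $l$ be the least index with $d_0(b,S_l\cap X_0)\preceq R$. Then $l\ge k$, and $b_l$ is an anchor. Indeed $d_t(b(t),S_{l-1}\cap X_t)\gg R$ follows from the previous paragraph if $l>k$, and from the triangle inequality if $l=k$.
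\end{proof}

In the situation of the theorem, the two frames are charts for all $t\in\D$ and their centres stay at distance $\preceq r$. By Proposition \ref{prop:chart}(1), the affine map between them and its inverse are $\preceq(r/r')^N$. So \eqref{eq:change} applies.

\section{Smoothness of the relative K\"ahler-Einstein metric}\label{sec:smooth}

\subsection{The strategy}

Let $\DD u_t=u_{t+\delta}-u_t$. In this section $t$ is real and $O(\delta)$. We show that $|\DD^k\rho|\preceq\delta^{k\gamma}$ on the regular part, for every $k$, with the exponent $\gamma$ of Proposition \ref{prop:stable}. Since $\gamma$ does not depend on $k$, this implies smoothness. We first treat $\hat\rho$. We then treat the integrals over the fibres, which control the normalization \eqref{eq:norm}.

\subsection{Differences of higher order}

\begin{prop}\label{prop:diff}
For all $k\ge1$ and $\e>0$ there is $\eta>0$ such that, for the fibre and for every admissible ball $Q$,
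$$
|\DD^k\p_t|+|\DD^k\f_t|\preceq\delta^{k\gamma-\e}\quad\text{on }T_{\delta^\eta}(Q).
$$
\end{prop}

\begin{proof}
The case $k=1$ is Proposition \ref{prop:stable}. Let $k\ge2$ and assume the result for lower orders. Put $\lambda=\delta^\eta$, $\mu=\lambda^{32m}$, and
$$
w=\DD^k\p_t,\qquad\hat w=\DD^k\f_t,\qquad E(Q)=\sup_{T_\lambda(Q)}(|w|+|\hat w|).
$$
Call a quantity {\em of order $l$} if for each $\e'>0$ it is $\preceq\delta^{l\gamma-\e'}$ once $\eta$ is small enough, independently of $Q$. Factors $\lambda^{-N}$ do not change the order.

\smallskip
\noindent{\bf Step 1.} We linearize. Let $u_t=(\p_t,\f_t)$. By the induction hypothesis and interpolation, $\DD^lu_t$ and its derivatives in $x$ are of order $l$ on $T_{\mu^2}\cap B(a(0),9)$, for $l<k$. So $\DD^ku_t$ and its derivatives are of order $k-1$. Let $P(s)=\sum_{l<k}\binom sl\DD^lu_t$. Then
$$
u_{t+s\delta}=P(s)\ \ (s=0,\dots,k-1),\qquad u_{t+k\delta}=P(k)+\DD^ku_t,
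$$
and $\partial_s^lP$ is of order $l$ on $[0,k]$.

Let $\mathcal N_t$ be a smooth non-linear differential operator with polynomially bounded coefficients, or composition with $\Gamma_t$, or $\Pi_t$, or a composite of these. By the chain rule, $\partial_s^k\,\mathcal N_{t+s\delta}(P(s))$ is of order $k$. Hence
\begin{equation}\label{eq:rule}
\DD^k\mathcal N_t(u_t)=\mathcal N_0'(u_0)\,\DD^ku_t+(\text{order }k).
\end{equation}
Apply this to \eqref{eq:MA}, to the definition of $\p_t$ and to \eqref{eq:change}. Up to errors of order $k$,
\begin{gather}
\Delta w=\beta\hat w,\qquad \hat w=R^2w+\Pi_0\hat w,\label{eq:lin}\\
\hat w'=\hat w,\qquad s^2w'=(1-\Pi'_0)w\quad\text{on }T_\lambda(Q').\label{eq:sub}
\end{gather}
For the fibre the second equation reads $\hat w=w$. In \eqref{eq:sub}, the ball $Q'$ has relative radius $s$ with $\mu\le s\ll1$. It is either concentric with $Q$ or given by Theorem \ref{thm:equi}. If $Q$ is the fibre, it is any admissible ball of such a radius.

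Fix $\eta$ so small that all these errors are $\preceq\mu^3\delta^{k\gamma-\e}$. Suppose that the conclusion fails for this $\eta$. Since $E(Q)\preceq1$, there is a largest exponent $\alpha<k\gamma-\e$ such that $E(Q)\preceq A:=\delta^\alpha$ for the fibre and all admissible balls. We shall prove that $E(Q)\preceq\lambda A$ for all of them, a contradiction.

\smallskip
\noindent{\bf Step 2.} We show that $|w|\preceq A$ on $T_\mu\cap B(a(0),5)$, and on all of $T_\mu$ for the fibre. Let $x$ be a point of this set and let $\mu\le s\le\lambda^{1/2}$. By Theorem \ref{thm:equi} and \eqref{eq:sub}, there is $h_s\in\cH_0$ with
$$
|w-h_s|\preceq s^2A\quad\text{on }B(x,10s)\cap\{\rr\ge\lambda s\}.
$$
Each $B(x,s)$ contains a ball of radius $cs$ on which $\rr\ge cs$. For $s=\lambda^{1/2}$ this ball lies in $T_\lambda$. So $|h_s|\preceq A$ on it, and hence on $B(x,s)$ by Proposition \ref{prop:chart}(1). In the same way $|h_s-h_{s'}|\preceq A$ on $B(x,s)$ when $s\le s'\le2s$. There are $O(|\log\delta|)$ dyadic steps, so $|h_\mu(x)|\preceq A$. As $\rr(x)\ge\mu$, we get $|w(x)|\preceq A$.

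\smallskip
\noindent{\bf Step 3.} For the fibre, Lemma \ref{lem:decay}(2) gives $|w|\preceq\lambda^5A$ on $T_{\lambda^4}$. By \eqref{eq:sub}, $E(Q)\preceq\lambda A$ for the fibre and for all admissible balls of radius $\succeq\lambda^2$.

Now let $(a,\lambda R)$ be admissible with $R\preceq\lambda$, and let $Q=(a,R)$. By \eqref{eq:lin} and Step 2,
$$
|\hat w|+|\Delta w|\preceq E(Q)+\lambda^2A\quad\text{on }T_\mu\cap B(a(0),5).
$$
Lemma \ref{lem:decay}(1) and \eqref{eq:sub} give $E(a,\lambda R)\preceq E(a,R)+\lambda A$. Every admissible ball is reached in finitely many such steps from one of radius $\succeq\lambda^2$. This completes the proof.
\end{proof}

\subsection{Integrals over the fibres}

\begin{prop}\label{prop:int}
Let $I(t)=\int_{X_t}\hat\rho\;\omega_t^{l}\wedge\theta^{m-l}$, where $0\le l\le m$. Then $|\DD^kI(0)|\preceq\delta^{k\gamma}$ for all $k\ge2$.
\end{prop}

\begin{proof}
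Fix $\e>0$. Take $\lambda=\delta^\eta$ with $\eta$ small, and an integer $\iota_0$ with $r:=\lambda^{\iota_0}\le\delta^k$. Distances are not rescaled in this proof. On $X_0$ consider the weight
$$
\varpi=\delta^{k\gamma-\e}+\mathbf 1_{\{\rr<30r\}} .
$$
For a ball $Q=(a,R)$ let $|Q|$ be the integral of $\varpi$ over $B(a(0),2R)$. For the fibre $Q_0$, integrate over $X_0$. By \eqref{eq:thin}, $|Q_0|\le C\delta^{k\gamma-\e}$. For a function $\Theta$ on the fibres $X_0,X_\delta,\dots,X_{k\delta}$, let $I_\Theta$ be the integral $I$ with the extra factor $\Theta$.

We construct admissible balls $Q_\iota=(a_\iota,\lambda^\iota)$, with frames $F_t^\iota$, and functions $0\le\Theta_\iota\le1$ supported in $\{|F^\iota_t|\le c_1\}$, such that
\begin{equation}\label{eq:ratio}
\frac{|\DD^kI_{\Theta_\iota}|}{|Q_\iota|}\le C\,\frac{|\DD^kI_{\Theta_{\iota+1}}|}{|Q_{\iota+1}|},\qquad \Theta_0=1 .
\end{equation}
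Given $Q_\iota$, choose a maximal $c\lambda^{\iota+1}$-separated set of points $b$ in $B(a_\iota(0),\lambda^\iota)$. Write $F_{b,\lambda^{\iota+1}}=\mathsf T_b\circ F_0^\iota$ with $\mathsf T_b$ affine. For $\iota=0$ we take the points in all of $X_0$, and replace $F^\iota_t$ by the monomials $\mathbf e$ of the affine set attached to $b$. Let $\zeta\ge0$ be a smooth function on $\C^\nu$ which equals $1$ on the ball of radius $c_1/4$ and is supported in the ball of radius $c_1/2$. Put
$$
\chi_b=\frac{\zeta(\mathsf T_bF_t^\iota)}{\sum_{b'}\zeta(\mathsf T_{b'}F_t^\iota)} .
$$
If $c$ is small, (F2) shows that the denominator is at least $1$ on the support of $\Theta_\iota$. So $I_{\Theta_\iota}=\sum_bI_{\Theta_\iota\chi_b}$. The balls $B(b,2\lambda^{\iota+1})$ have bounded overlap, so \eqref{eq:ratio} holds for some $b$, with $\Theta_{\iota+1}=\Theta_\iota\chi_b$. Extend this $b$ to $Q_{\iota+1}$ by Theorem \ref{thm:equi}. The affine map from $F_t^\iota$ to $F_t^{\iota+1}$ differs from $\mathsf T_b$ by $\preceq\delta\lambda^{-N}$, so the support condition holds.

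Consider the last ball $Q=(a,r)$, with its frame $F_t$ and its function $\Theta$. Suppose first that $\rr(a(0))\le20r$. Then $|Q|\ge cr^{2m}$. Also $|I_\Theta|\preceq r^{2m}$, because $F_t$ is a chart and $\theta\le C\omega_t$.

Suppose next that $\rr(a(0))>20r$. Then $\Phi_t$ is defined on $B(a(0),2r)$, and the image of this ball contains the support of $\Theta$. Each $F_t^\iota$, and also $(z-z(a(t)))/r$, is an affine function of $F_t$ with coefficients holomorphic on $\D$ and $\preceq1$. So the pulled back integrand is $r^{2m}$ times a smooth expression in $t$, $\f_t$ and the first two derivatives of $\p_t$. Its coefficients have derivatives $\preceq\lambda^{-N}$, with $N$ independent of $\eta$ and $\iota_0$. For $\eta$ small, Proposition \ref{prop:diff} and \eqref{eq:rule} give $|\DD^kI_\Theta|\preceq\delta^{k\gamma-\e}r^{2m}$.

In both cases $|\DD^kI_\Theta|\preceq|Q|$. By \eqref{eq:ratio}, $|\DD^kI|\preceq|Q_0|\preceq\delta^{k\gamma-\e}$, and $\e$ was arbitrary.
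\end{proof}

\subsection{Proof of Theorems A and B and of Corollary C}

The difference $\rho-\hat\rho$ is constant on each $X_t$. It is zero if $\beta=1$, and equals $-\int\hat\rho\,\theta^m/\int\theta^m$ if $\beta=0$. By Proposition \ref{prop:int}, its differences of order $k$ are $\preceq\delta^{k\gamma}$. The same therefore holds for the integrals in Theorem B.

Let $x$ be a regular point of a fibre over $Y^\circ$, and choose holomorphic product coordinates near $x$. This trivialization differs from the maps $\Phi_t$ of the fibre by a smooth family of diffeomorphisms. Proposition \ref{prop:diff} and \eqref{eq:rule} thus give $|\DD^k\rho|\preceq\delta^{k\gamma}$ in these coordinates.

The sequences $\delta_i,y_i,v_i$ were arbitrary. So for each $k\ge2$, the difference of order $k$ of $\rho$ with a small step $h$ in the base is at most $|h|^{k\gamma/2}$, uniformly near $x$. By Marchaud's inequality, $\rho$ has locally bounded derivatives of all orders in the base variables. By Lemma \ref{lem:unif} the same is true in the fibre variables. After multiplying by a cut-off function and taking Fourier transforms, we see that $\rho$ lies locally in every Sobolev space. Hence it is smooth. Marchaud's inequality also shows that the integrals are smooth on $Y^\circ$. This proves Theorem B.

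The generic fibre of the Iitaka fibration is klt with torsion canonical bundle, and $\bigcup_{y\in Y^\circ}X_y^{reg}$ is Zariski open. So Theorem A follows from case (i).

In case (ii) the Weil-Petersson current is, up to a constant factor,
$$
p_*\theta^{m+1}+dd^c\sum_{l=0}^m\int_{X_y}\rho_y\;\omega_y^{l}\wedge\theta^{m-l}.
$$
The first term is smooth on $Y^\circ$, since it can be computed on the simultaneous resolution. The second is smooth by Theorem B. This proves Corollary C. \qed

\end{document}
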